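\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\renewcommand{\phi}{\varphi}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}

\title[Constant scalar curvature on non-ruled surfaces]{Constant scalar
curvature metrics and optimal destabilization on non-ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a polarized surface of non-negative Kodaira dimension has a
constant scalar curvature K\"ahler metric if and only if it is K-stable with
respect to test configurations with real coefficients, and that a bounded
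family of these suffices. Locally in the ample cone, existence is therefore
decided by finitely many polynomial inequalities. In the unstable case the
infimum of the Calabi functional is realized by a destabilizer with finitely
many explicit pieces. This determines the limiting distribution of the scalar
curvature along any Calabi flow that exists for all time.
\end{abstract}
\maketitle

Let $X$ be a smooth complex projective surface with canonical class $K$, and
let $L$ be an ample $\mathbf{Q}$-divisor. Put $V=L^2$, and let
$\hat S=-2K\cdot L/V$ be the average scalar curvature of the metrics in
$c_1(L)$. A \emph{model} $(Y,\Delta)$ is a composition of blow-ups
$\pi:Y\to X$, together with a simple normal crossing (snc) divisor
$\Delta=\sum D_i$ containing all exceptional curves. We identify classes on
$X$ with their pullbacks. A \emph{path} on $(Y,\Delta)$ is a family of
$\mathbf{R}$-divisors
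\[ N_\tau=\sum x_i(\tau)D_i,\qquad \tau\in(-\infty,T], \]
such that $P_\tau=L-N_\tau$ is nef, and the $x_i$ are continuous, convex, and
zero for $\tau\ll0$. It is \emph{nontrivial} if $N_T\neq0$. Writing
$\Delta_\tau$ for the reduced support of $N_\tau$, we set
\[ \M(N)=\frac2V\int_{-\infty}^T\Big((K_Y+\Delta_\tau)\cdot P_\tau
   +\frac{\hat S}{2}P_\tau^2\Big)\,d\tau. \]
A piecewise linear path will be called a \emph{real test configuration}. If
it is linear between the points $\tau_0<\dots<\tau_r=T$, with $N_{\tau_0}=0$,
we say that it has $r$ pieces. In that case, with $P_j=P_{\tau_j}$,
\begin{equation}\label{eq:sum}
V\M(N)=\sum_{j=1}^r(\tau_j-\tau_{j-1})\Big[(K_Y+\Delta_{\tau_j})\cdot
(P_{j-1}+P_j)+\frac{\hat S}{3}(P_{j-1}^2+P_{j-1}\cdot P_j+P_j^2)\Big].
\end{equation}
If the data are rational and the $P_j$ are semiample, then $N$ defines an
ordinary test configuration, and $\M$ plays the role of the Donaldson-Futaki
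invariant. One curve and one piece give the slope test of
Ross-Thomas~\cite{RT}. We prove the following form of the Yau-Tian-Donaldson
conjecture for constant scalar curvature K\"ahler (cscK) metrics.

\begin{thm}\label{thm:main}
Let $X$ have non-negative Kodaira dimension. The following are equivalent.
\begin{itemize}
\item[(a)] There is a cscK metric in $c_1(L)$.
\item[(b)] The Mabuchi energy is proper on $c_1(L)$.
\item[(c)] $\M(N)>0$ for every nontrivial real test configuration $N$.
\end{itemize}
Moreover, let $\Omega$ be a compact polytope in the ample cone. There are one
model $(Y,\Delta)$ and one integer $r$ such that for all $L\in\Omega$ it is
enough to check (c) on $(Y,\Delta)$, with at most $r$ pieces. The rational
classes in $\Omega$ satisfying (a) are the rational points of a semialgebraic
set.
\end{thm}

The equivalence of (a) and (b) is due to Berman-Darvas-Lu~\cite{BDL} and
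Chen-Cheng~\cite{CC}. Donaldson~\cite{Don02} conjectured that the existence
of a cscK metric is equivalent to K-polystability, and he proved this for
toric surfaces~\cite{Don09}. Liu~\cite{Liu} recently disproved the conjecture
in dimension five, using an irrational destabilizer of the kind found in
\cite{ACGT}. On the other hand, Boucksom-Jonsson~\cite{BJ2},
Darvas-Zhang~\cite{DZ} and Trusiani~\cite{Tru} have characterized existence by
stronger conditions. These ask either for positivity on a completion of the
space of test configurations, or for a uniform bound over all of them, so they
do not produce a destabilizer given by finitely many data.
Theorem~\ref{thm:main} does, and in this respect it is an analogue of the
finite generation theorem of Liu-Xu-Zhuang~\cite{LXZ} for Fano varieties. For
$c_1(X)<0$, Song-Weinkove~\cite{SW} found a region of the ample cone where (b)
holds, and Ross~\cite{Ross} found classes where it fails. In
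Example~\ref{ex} we find the exact boundary for a class of such surfaces.

The proof has two new ingredients: a bound on the degree of the curves that
can occur in a destabilizing path, and a regularity theorem for minimizing
paths. We use Trusiani's theorem to pass from uniform stability to metrics.
Paths are an algebraic version of the test curves of Ross-Witt
Nystr\"om~\cite{RWN}, and we compute $\M$ by differentiating volumes, as in
Li~\cite{Li2} and Boucksom-Jonsson~\cite{BJ1}. Hattori~\cite{Hat} earlier
studied J-stability of surfaces by decomposing test configurations into nef
divisors and applying the Hodge index theorem.

The same method describes the unstable case, which is where the Calabi flow
$\partial_t\phi=S(\omega_\phi)-\hat S$ is least understood. Write
$\Ca(\omega)=V^{-1}\int_X(S(\omega)-\hat S)^2\omega^2$. Donaldson's
conjecture~\cite{Don05} that $\inf\Ca$ is computed by test configurations was
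proved by Hisamoto~\cite{His2}, and Xia~\cite{Xia} showed that there is an
optimal destabilizing geodesic ray. The structure of the optimal destabilizer
was studied by Sz\'ekelyhidi on a ruled surface~\cite{SzRuled} and on toric
varieties~\cite{SzToric}. The next result requires no symmetry. For a path
$N$, let $\nu$ be the probability measure on $(-\infty,T]$ with
$\nu((\tau,T])=P_\tau^2/V$ for $\tau<T$, and let $\Vert N\Vert_2$ be its
standard deviation.

\begin{thm}\label{thm:opt}
Let $X$ have non-negative Kodaira dimension, and suppose that $(X,L)$ is
K-unstable. There is a path $N$, with $\nu$ of mean $\hat S$, such that
\[ \inf_{\omega\in c_1(L)}\Ca(\omega)^{1/2}
   =\frac{-\M(N)}{\Vert N\Vert_2}=\Vert N\Vert_2. \]
It satisfies $T\leqslant0$ and $P_T^2>0$, and $(-\infty,T]$ is a finite union
of intervals on each of which
\[ N_\tau=U+\tau U'+|\tau|^{-1}W. \]
Here $U,U'$ are $\mathbf{R}$-divisors, and $W$ is either zero or an effective
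$\mathbf{Q}$-divisor with negative definite support. For every
$\omega\in c_1(L)$, the quadratic Wasserstein distance from $\nu$ to the
distribution of $S(\omega)$ with respect to $\omega^2/V$ is at most
$(\Ca(\omega)-\inf\Ca)^{1/2}$.
\end{thm}

Sz\'ekelyhidi~\cite[Theorem 2]{Sz} proved that a Calabi flow with uniformly
bounded curvature converges when the Mabuchi energy is proper, with the aim of
relating convergence to algebro-geometric stability. Streets~\cite{Str} proved
that a flow existing for all time minimizes $\Ca$. Combined with these
results, our theorems give the following.

\begin{cor}
Let $X$ have non-negative Kodaira dimension, and let $\omega_t$,
$t\in[0,\infty)$, solve the Calabi flow in $c_1(L)$. If the curvature is
uniformly bounded, then the flow converges smoothly to a cscK metric if and
only if (c) holds. If $(X,L)$ is K-unstable then, with no curvature
assumption, the distribution of $S(\omega_t)$ converges to $\nu$.
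\end{cor}

In Donaldson's conjectural picture~\cite{Don04}, and by analogy with
\cite{SzRuled}, the atom of $\nu$ at $T$ should correspond to a complete cscK
metric on an open part of $X$, and the intervals with $W\ne0$ to collapsing
circle bundles. We do not prove this geometric convergence. Our method also
does not cover ruled surfaces.

\section{Background material}

\subsection*{Test configurations}
Our reference is Boucksom-Hisamoto-Jonsson~\cite{BHJ}. Test configurations
are normal and semiample, and we pull them back to a smooth compactification
$\mathcal{Y}$ dominating $X\times\mathbf{P}^1$, with central fibre
$\sum b_EE$. Each $E$ defines a valuation $v_E$ on $X$. It is trivial for the
strict transform of $X\times\{0\}$, and otherwise it is a positive rational
multiple of some $\ord_D$, with $D$ a prime divisor over $X$. Every such
multiple occurs if $\mathcal{Y}$ is taken high enough. The polarization and
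the relative log canonical class are
\[ \mathcal{L}=L+\sum b_E\phi_EE,\qquad
   K^{\log}=K+\sum b_EA(v_E)E, \]
where $\phi_E\in\mathbf{Q}$ and $A$ is the log discrepancy. Let $T$ be the
value of $\phi_E$ at the trivial valuation. After adding a multiple of the
fibre, all $\phi_E$ are positive and $\mathcal{L}$ is nef and big. The
non-Archimedean Mabuchi energy is
\[ M^\NA=V^{-1}\big(K^{\log}\cdot\mathcal{L}^2
   +\tfrac13\hat S\mathcal{L}^3\big). \]
Up to normalization it is the Donaldson-Futaki invariant when the central
fibre is reduced, and $(X,L)$ is K-unstable if $M^\NA<0$ for some test
configuration.

For small rational $\epsilon\geqslant0$, let $\vol_\epsilon(\tau)$ be the
volume of the graded linear series
\[ \{\sigma\in H^0(X,k(L+\epsilon K))\,:\,v_E(\sigma)\geqslant
   k(\tau-\phi_E-\epsilon A(v_E))\text{ for all }E\}. \]
By \cite[\S5]{BHJ}, $\vol_0(\tau)>0$ for $\tau<T$, the Duistermaat-Heckman
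measure is $-V^{-1}d\vol_0$, and $J^\NA$ is $T$ minus its mean. Decomposing
sections on $\mathcal{Y}$ by weight gives
$\vol(\mathcal{L}+\epsilon K^{\log})=3\int_0^T\vol_\epsilon\,d\tau$. The
volume of a nef and big class $\mathcal{L}$ on an $n$-fold has derivative
$n\mathcal{L}^{n-1}\cdot D$ in the direction $D$, by \cite{BFJ}. Hence
\begin{equation}\label{eq:MNA}
VM^\NA=\frac{d}{d\epsilon}\Big|_{0^+}\int_0^T\vol_\epsilon(\tau)\,d\tau
+\hat S\int_0^T\vol_0(\tau)\,d\tau.
\end{equation}

\subsection*{Stability and the Calabi functional}
A surface of non-negative Kodaira dimension has pseudoeffective canonical
class, and no connected linear algebraic group acts on it nontrivially. For
such $X$ we use the following results. The first is \cite[Theorem A]{Tru},
together with \cite{BDL,CC} and \cite[\S8]{BHJ}.

\begin{prop}\label{prop:Tru}
Conditions (a) and (b) of Theorem~\ref{thm:main} are each equivalent to the
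existence of $\delta>0$ such that $M^\NA\geqslant\delta J^\NA$ for all test
configurations.
\end{prop}

\begin{prop}[\cite{Don05,His2}]\label{prop:His}
If $(X,L)$ is K-unstable, then $\inf\Ca^{1/2}$ is the supremum, over
nontrivial test configurations, of $-M^\NA$ divided by the standard deviation
of the Duistermaat-Heckman measure.
\end{prop}

\begin{prop}\label{prop:ray}
Given $\omega\in c_1(L)$ and a test configuration, there is a bounded function
$f$ on $X$ whose distribution with respect to $\omega^2/V$ is the
Duistermaat-Heckman measure, and such that
$M^\NA\geqslant V^{-1}\int_X(\hat S-S(\omega))f\,\omega^2$.
\end{prop}

Here $f$ is the initial velocity of the associated geodesic ray. Its
distribution is computed in \cite{His1}. The inequality follows from the
convexity of the Mabuchi energy~\cite{BB} and the slope formula~\cite{Li1}.

\subsection*{Divisors on surfaces}
The negative part of the Zariski decomposition of a big divisor $B$ is the
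smallest effective divisor $N$ with $B-N$ nef. The nef cone is locally
polyhedral inside the big cone~\cite{BKS}. By the Hodge index theorem, the
curves orthogonal to a nef and big class have negative definite intersection
matrix.

We also use two standard facts about a symmetric matrix $Q$ with non-negative
off-diagonal entries. If $Q\xi<0$ componentwise for some $\xi\geqslant0$, then
$Q$ is negative definite. If $Q$ is negative definite, then $-Q^{-1}$ has
non-negative entries.

\section{Proofs of the results}
From now on $K$ is pseudoeffective, so $\hat S\leqslant0$. Fix a very ample
divisor $H$ on $X$ and put $m=L\cdot H$.

\subsection*{Paths and test configurations}
The coefficients of a path are non-negative, and strictly increasing where
they are positive. So for $\tau<T$ we have $N_\tau\leqslant\theta N_T$ with
$\theta<1$, and $P_\tau$ is big. Let $a_i$ be the log discrepancy of $D_i$,
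and put
\[ \Theta_\tau=\sum_{x_i(\tau)>0}a_iD_i,\qquad
   h(\tau)=\Theta_\tau\cdot P_\tau,\qquad |N_\tau|=\sum x_i(\tau). \]
An exceptional curve $E$ outside $\Delta_\tau$ has
$0\leqslant P_\tau\cdot E=-N_\tau\cdot E\leqslant0$. It follows that
$h=(K_{Y/X}+\Delta_\tau)\cdot P_\tau$. Dropping $\tau$ from the notation, the
integrand of $\M$ is
\begin{equation}\label{eq:beta}
\beta=h+K\cdot P-\tfrac12|\hat S|P^2=h-K\cdot N+\tfrac12|\hat S|(V-P^2).
\end{equation}
We also define
\begin{gather*}
J(N)=\frac1V\int_{-\infty}^T(V-P^2)\,d\tau,\qquad
\Vert N\Vert_1=\frac2V\int_{-\infty}^TN\cdot P\,d\tau,\\
\G(N)=\M(N)+\frac12\int(\tau-\hat S)^2\,d\nu.
\end{gather*}
Note that $V-P^2=L\cdot N+N\cdot P$ is positive whenever $N\neq0$. Integration
by parts gives
\begin{equation}\label{eq:G}
\G(N)=\frac12(T-\hat S)^2+\frac2V\int_{-\infty}^T
\Big(\beta+\frac12(\hat S-\tau)(V-P^2)\Big)d\tau.
\end{equation}
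The integrand here differs from $(K_Y+\Delta_\tau)\cdot P+\frac12\tau P^2$ by
$\frac12(\hat S-\tau)V$. If we \emph{truncate} the path by decreasing $T$,
the derivative of $\G$ in $T$ is therefore
\begin{equation}\label{eq:dG}
\tfrac2V\big((K_Y+\Delta_T)\cdot P_T+\tfrac12TP_T^2\big).
\end{equation}
None of these quantities changes when a path is pulled back to a higher model.

\begin{lem}\label{lem:basic}
Every path has the following properties.
\begin{itemize}
\item[(i)] $x_i\leqslant ma_i$, and hence $N\cdot P\leqslant mh$.
\item[(ii)] $J(N)\leqslant2\Vert N\Vert_1$, and $\M(N)\geqslant-CJ(N)$ with $C$
uniform for $L\in\Omega$.
\item[(iii)] Let $\mu:Y\to Y'$ be a morphism to a smooth surface over $X$, and
let $\Delta'$ be an snc divisor on $Y'$ whose strict transform lies in
$\Delta_\tau$. Then $P'=\mu_*P_\tau$ is nef, $P'^2\geqslant P_\tau^2$, and
$(K_{Y'}+\Delta')\cdot P'\leqslant(K_Y+\Delta_\tau)\cdot P_\tau$.
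\end{itemize}
\end{lem}

\begin{proof}
(i) Choose an effective exceptional $\mathbf{Q}$-divisor $E$ with $L-E$ ample.
The ample class $P+\epsilon(L-E)$ contains an effective divisor $B$. Then
$N+B+\epsilon E$ is the pullback of an effective divisor on $X$ of class
$(1+\epsilon)L$, whose multiplicities are at most $(1+\epsilon)m$. A divisor
with multiplicities at most $1$ is log canonical, so
$x_i\leqslant(1+\epsilon)ma_i$. Let $\epsilon\to0$.

(ii) The function $n=L\cdot N/V$ is convex, vanishes for $\tau\ll0$, and takes
values in $[0,1]$. Therefore $\int n^2\leqslant\frac23\int n$. The Hodge index
theorem gives $N\cdot P=L\cdot P-P^2\geqslant Vn(1-n)$. So
$\int L\cdot N\leqslant3\int N\cdot P$, which proves the first inequality. The
second follows from \eqref{eq:beta} and
$K\cdot N\leqslant CL\cdot N\leqslant C(V-P^2)$.

(iii) The first two claims are standard. Since $(Y',\Delta')$ is log
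canonical, $K_Y+\Delta_\tau-\mu^*(K_{Y'}+\Delta')$ has non-negative
coefficients, except on exceptional curves outside $\Delta_\tau$. These curves
are orthogonal to $P_\tau$.
\end{proof}

\begin{prop}\label{prop:tc}
For every test configuration there is a path with $\M(N)\leqslant M^\NA$, whose
measure $\nu$ is the Duistermaat-Heckman measure. Conversely, for every path
there is a sequence of test configurations with
$\limsup M^\NA\leqslant\M(N)$ and $J^\NA\to J(N)$, whose Duistermaat-Heckman
measures converge to $\nu$ and are supported in a fixed bounded interval.
\end{prop}

\begin{proof}
Given a test configuration, choose $Y$ containing the divisors that define the
nontrivial $v_E$. Let $Z_{\tau,\epsilon}$ be the smallest effective divisor
on $Y$ with $v_E(Z_{\tau,\epsilon})\geqslant\tau-\phi_E-\epsilon A(v_E)$ for
all nontrivial $v_E$. For $\tau<T$ we have
$\vol_\epsilon(\tau)=\vol(L+\epsilon K-Z_{\tau,\epsilon})$, which is uniformly
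Lipschitz in $\epsilon$.

Let $N_\tau$ be the smallest divisor with $N_\tau\geqslant Z_{\tau,0}$ and
$P_\tau=L-N_\tau$ nef. Then $P_\tau$ is the positive part of $L-Z_{\tau,0}$, so
$\vol_0(\tau)=P_\tau^2$. By minimality, $N_\tau$ is increasing and convex in
$\tau$. Its components outside $Z_{\tau,0}$ are negative definite, so only
finitely many curves occur altogether. After further blow-ups they lie in an
snc divisor. The coefficients are bounded as in Lemma~\ref{lem:basic}(i), so
$N$ extends continuously to $\tau=T$ and is a path.

For fixed $\tau$ and small $\epsilon$ we have
$Z_{\tau,\epsilon}\leqslant N_\tau-\epsilon\Theta_\tau$, and so
\[ \vol_\epsilon(\tau)\geqslant\vol(P_\tau+\epsilon(K+\Theta_\tau))
   =P_\tau^2+2\epsilon(K\cdot P_\tau+h(\tau))+o(\epsilon). \]
Now \eqref{eq:MNA} and Fatou's lemma give $M^\NA\geqslant\M(N)$.

Conversely, let $N$ be a path vanishing for $\tau\leqslant\tau_0$, where
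$\tau_0<T$ is rational. With $E$ as in the previous proof, replace $N_\tau$ by
\[ (1-\epsilon)N_\tau+\epsilon\,\frac{(\tau-\tau_0)_+}{T-\tau_0}\,E. \]
Then $P_\tau$ is ample for $\tau>\tau_0$. Decrease $T$ slightly to a rational
number, and interpolate linearly along a fine rational partition. Approximate
the slopes by rational numbers, preserving their order and their vanishing.
Outside a small set of times these operations change $\Delta_\tau$ only by
exceptional curves, so they change $\M$, $J$ and $\nu$ arbitrarily little.

We may thus assume that $N$ is a real test configuration with rational data and
semiample $P_j$. For divisible $k$ let $\mathfrak{b}_j$ be the base ideal of
$H^0(Y,kP_j)\subset H^0(X,kL)$. The normalized blow-up of
$\sum\mathfrak{b}_jt^{k(T-\tau_j)}$ is a test configuration with
\[ \phi_E=\max_\tau\,(\tau-v_E(N_\tau)). \]
We may assume that the $v_E$ include $q^{-1}\ord_{D_i}$ for every nonzero slope
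$q$ of every $x_i$. If $x_i$ is positive with slope $q$ at $\tau$, the
corresponding condition in the definition of $\vol_\epsilon(\tau)$ reads
$\ord_{D_i}\sigma\geqslant k(x_i(\tau)-\epsilon a_i)$. Hence
$\vol_\epsilon(\tau)\leqslant\vol(P_\tau+\epsilon(K+\Theta_\tau))$. Equality
holds for $\epsilon=0$, because the sections of multiples of $P_\tau$ satisfy
all the conditions. So the Duistermaat-Heckman measure is $\nu$, and
\eqref{eq:MNA} gives $M^\NA\leqslant\M(N)$.
\end{proof}

Taking infima and suprema over nontrivial paths, put
\[ \delta=\inf\frac{\M(N)}{J(N)},\qquad
   \rho=\sup\frac{-\M(N)}{\Vert N\Vert_2}. \]
By Propositions \ref{prop:Tru}, \ref{prop:His} and \ref{prop:tc}, a cscK metric
exists if and only if $\delta>0$, and in the K-unstable case
$\inf\Ca=\rho^2$. Translating and rescaling $\tau$ in a path with $\M(N)<0$,
the least value of $\G$ that we obtain is $-\M(N)^2/(2\Vert N\Vert_2^2)$. So in
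the K-unstable case $\inf\G=-\rho^2/2$.

If $\hat S=0$, then $K$ is numerically trivial and $\beta=h$. By
Lemma~\ref{lem:basic} we have $\delta>0$, and there is nothing more to prove.
We assume from now on that $\hat S<0$.

\subsection*{Bounding the curves}

\begin{lem}\label{lem:degree}
There is a constant $d_0$, uniform for $L\in\Omega$, with the following
property. If $\tau<T$ and $h(\tau)\leqslant|\hat S|P_\tau^2$, then
$P_\tau^2\geqslant V/(1+m|\hat S|)^2$, and the reduced support $\Gamma$ of
$\pi_*N_\tau$ satisfies $L\cdot\Gamma\leqslant d_0$.
\end{lem}

\begin{proof}
Write $c=|\hat S|$. By Lemma~\ref{lem:basic}(i),
$L\cdot P=P^2+N\cdot P\leqslant(1+mc)P^2$. Since
$VP^2\leqslant(L\cdot P)^2$, the first claim follows.

Let $E_p$ be the total transforms of the exceptional curves of the successive
blow-ups. Then $K_{Y/X}=\sum E_p$, and the strict transform of $\Gamma$ is
$\tilde\Gamma=\Gamma-\sum m_pE_p$. Consider
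\[ \Gamma'=\tilde\Gamma+\sum_{m_p\geqslant1}E_p=\Gamma-\sum(m_p-1)_+E_p. \]
We have $0\leqslant\Gamma'\leqslant K_{Y/X}+\Delta_\tau$, so
$0\leqslant P\cdot\Gamma'\leqslant cP^2$. Let $d=L\cdot\Gamma$, and let $n$ be
the number of components of $\Gamma$. Adjunction gives
$\tilde\Gamma\cdot(K_Y+\tilde\Gamma)\geqslant-2n$, and therefore
\[ \Gamma'^2\geqslant\Gamma^2-\sum m_p(m_p-1)\geqslant-K\cdot\Gamma-2n
   \geqslant-Cd. \]
Let $\Gamma''$ and $L''$ be the projections of $\Gamma'$ and $L$ to the
negative definite space $P^\perp$. Since $P^2\leqslant L\cdot P\leqslant V$, we
have $-\Gamma''^2\leqslant c^2V+Cd$ and $-L''^2\leqslant(1+mc)V$. Thus
\[ d=L\cdot\Gamma'=\frac{(P\cdot\Gamma')(P\cdot L)}{P^2}+L''\cdot\Gamma''
   \leqslant cV+\sqrt{(1+mc)V(c^2V+Cd)}, \]
which bounds $d$.
\end{proof}

\begin{prop}\label{prop:model}
There is a model $(Y,\Delta)$ such that for all $L\in\Omega$ the following
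hold.
\begin{itemize}
\item[(i)] If $\delta\leqslant0$, then for every $\epsilon>0$ there is a path
on $(Y,\Delta)$ with $\M(N)-\delta J(N)<\epsilon\Vert N\Vert_1$.
\item[(ii)] If $\delta<0$, then $\G$ has a minimizing sequence on $(Y,\Delta)$
with $T\leqslant0$.
\end{itemize}
\end{prop}

\begin{proof}
The reduced curves $\Gamma\subset X$ of degree at most $d_0$ form a bounded
family. By generic smoothness and Noetherian induction, they have log
resolutions fitting into finitely many smooth families of models
$(Y_b,\Delta_b)$ over irreducible bases. Here $\Delta_b$ consists of the strict
transform of $\Gamma$ and the exceptional curves, and we may assume that its
components vary in smooth families. Intersection numbers and log discrepancies
are constant in each family.

If $b$ is very general, then every curve on $Y_b$ specializes to an effective
cycle on each other member of the family. So if $L-\sum x_iD_i$ is nef on some
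member, it is nef on $Y_b$. Any path on a member can therefore be moved to
$Y_b$, with the same coefficients and the same invariants. We choose one very
general member of each family, and let $(Y,\Delta)$ be a model dominating all
of these, with $\Delta$ containing their boundaries.

Given any path, let $T'$ be the supremum of those $\tau<T$ with
$h\leqslant|\hat S|P^2$. By Lemma~\ref{lem:degree}, the truncation at $T'$ is
supported on $X$ along a curve $\Gamma$ of degree at most $d_0$. On $(T',T)$,
the inequality $K\cdot P\geqslant0$ gives
\begin{equation}\label{eq:late}
\beta\geqslant h/2\geqslant N\cdot P/(2m).
\end{equation}

For (i), we may assume $\epsilon\leqslant\min\{1/(2m),|\hat S|/2\}$. By
Lemma~\ref{lem:basic}(ii) there is a path, on some model, satisfying the
required inequality. By \eqref{eq:late} its truncation at $T'$ satisfies it
too. The integrand of $\M-\delta J-\epsilon\Vert\cdot\Vert_1$ is, up to a
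constant,
\[ (K_Y+\Delta_\tau)\cdot P-\epsilon L\cdot P
   +\tfrac12(\hat S+\delta+2\epsilon)P^2, \]
and the last coefficient is non-positive. We pull the path back to a model
dominating the chosen log resolution of $\Gamma$, and push it forward to that
resolution. By Lemma~\ref{lem:basic}(iii) the integrand does not increase. We
then move the path to the very general member, and pull it back to $Y$.

For (ii), start with a path with $\M(N)<0$. Truncation at $T'$ does not
increase $\M$. It replaces $\nu$ by its image under
$\tau\mapsto\min\{\tau,T'\}$, so it does not increase $\Vert N\Vert_2$ either.
Translate and rescale $\tau$ so as to minimize $\G$. If now $T>0$, truncate at
$0$, which does not increase $\G$ by \eqref{eq:dG}. In \eqref{eq:G} the
coefficient of $P^2$ is then non-positive, and we push forward as before.
\end{proof}

\subsection*{Existence and regularity of minimizers}
We fix the model of Proposition~\ref{prop:model}. To take limits we need
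\emph{generalized paths}. For these, instead of vanishing for $\tau\ll0$, we
ask that $x_i\geqslant0$, that $\int|N_\tau|\,d\tau<\infty$, and that $N_\tau$
is exceptional for $\tau\ll0$. Monotonicity then gives $|\tau||N_\tau|\to0$ as
$\tau\to-\infty$.

If $N$ is a generalized path, then $(1+\epsilon(\tau-T))_+N_\tau$ is a path.
As $\epsilon\to0$, its invariants $\M,J,\G$ converge to those of $N$, by
dominated and monotone convergence. So allowing generalized paths changes
neither $\delta$ nor $\inf\G$.

\begin{lem}\label{lem:exist}
If $\delta\leqslant0$, there is a nontrivial generalized path on $(Y,\Delta)$
with $\M(N)=\delta J(N)$. If $\delta<0$, then $\G$ is minimized by a
generalized path on $(Y,\Delta)$ with $T\leqslant0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:basic}(i), $N$ takes values in a fixed compact set. On this
set $\beta$ is bounded and lower semicontinuous. We claim that there are
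$\eta,c>0$ such that if $|N|\leqslant\eta$, then $\beta\geqslant c|N|$, and
$\beta\geqslant c$ unless $N$ is exceptional. Indeed, if $N$ contains a
non-exceptional $D_i$, then $h\geqslant P\cdot D_i\geqslant L\cdot D_i-C|N|$.
If $N=\sum y_pE_p$ is exceptional, then $y_p=P\cdot E_p\geqslant0$, so
$K\cdot N=0$ and $h\geqslant\sum y_p\geqslant c|N|$. The claim now follows from
\eqref{eq:beta}.

Take paths $N^j$ as in Proposition~\ref{prop:model}(i), with
$\epsilon_j\to0$. For large $j$ the integrand
$\beta+\frac12|\delta|(V-P^2)-\epsilon_jN\cdot P$ is at least $\beta/2$
wherever $|N|\leqslant\eta$. Its integral is negative, so $|N^j_T|>\eta$. We
translate and rescale so that $T=0$ and $|N^j_{-1}|=\eta$. A subsequence
converges locally uniformly on $(-\infty,0)$, and the limit $N$ extends
continuously to $0$. The integrands are non-negative on $(-\infty,-1]$ and
bounded on $[-1,0]$, so Fatou's lemma gives $\M(N)-\delta J(N)\leqslant0$. By
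the claim, $N$ is a generalized path. It is nontrivial, and equality holds by
the definition of $\delta$.

For $\G$, note that $V-P^2$ has a positive lower bound where
$|N|\geqslant\eta$. So there is $\tau_1<\hat S$ such that for
$\tau\leqslant\tau_1$ the integrand in \eqref{eq:G} is at least $c|N|$, and at
least $c$ unless $N$ is exceptional. Since $\inf\G<0$, the sequence in
Proposition~\ref{prop:model}(ii) eventually has $T\in[\tau_1,0]$. We pass to a
limit using Fatou's lemma in the same way.
\end{proof}

Both minimizers satisfy the hypothesis of the next result, with
$s=\hat S+\delta$ and $s=\tau$ respectively.

\begin{prop}\label{prop:reg}
Let $N$ be a generalized path on $(Y,\Delta)$. Let $s$ be a negative constant,
or let $s=\tau$ and $T\leqslant0$. Suppose that the integral of
\begin{equation}\label{eq:lag}
(K_Y+\Delta_\tau)\cdot P_\tau+\tfrac12sP_\tau^2
\end{equation}
cannot be decreased by changing $N$ on a compact subset of $(-\infty,T)$. Then
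there are $\tau_0<\dots<\tau_r=T$, with $N_{\tau_0}=0$, such that the following
hold.
\begin{itemize}
\item[(i)] If $s$ is constant, then linear interpolation of $N$ at the $\tau_j$
does not change the integral. The number $r$ is bounded in terms of
$(Y,\Delta)$ and upper bounds for $m$ and $|s|$.
\item[(ii)] If $s=\tau$, then on each $[\tau_{j-1},\tau_j]$ the path has the
form stated in Theorem~\ref{thm:opt}.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: variations.} Let $I\subset(-\infty,T)$ be an open interval on
which $\Delta_\tau=\Delta_I$ is constant. Indices will refer to components of
$\Delta_I$. Put $p_i(\tau)=P_\tau\cdot D_i$. We call $i$
\begin{itemize}
\item \emph{contracted} if $p_i=0$ on $I$;
\item \emph{free} if $p_i>0$ on $I$;
\item \emph{oscillating} if $p_i$ vanishes at two points of $I$ and is
positive between them.
\end{itemize}
The contracted curves are negative definite, since $P_\tau$ is big. If $i$ is
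not contracted, there is a unique effective $D_i^\sharp$, obtained by adding
contracted curves to $D_i$, which is orthogonal to all contracted curves. On
$I$ we have
\[ N_\tau=N^0+\sum x_i(\tau)D_i^\sharp, \]
where $N^0$ is constant and the sum is over the indices that are not
contracted. For $i\neq j$ we have $D_i^\sharp\cdot D_j^\sharp\geqslant0$. So
$p_i=P\cdot D_i^\sharp$ is an affine function of the $x_j$, non-increasing in
$x_j$ for $j\ne i$.

Let $R=\sum u_iD_i^\sharp$, where the $u_i$ are compactly supported in $I$ and
the $x_i+u_i$ are convex. All coefficients of $N+R$ are then convex, and its
support is unchanged. It is a generalized path provided that the new $p_i$ are
non-negative, and that either $R\leqslant0$ or $R$ is small. Indeed, in both
cases $N_\tau+R_\tau\leqslant N_{\tau'}$ for some $\tau'\in I$, so curves
outside $\Delta_I$ keep non-negative degree. Put
\[ \kappa_i=(K_Y+\Delta_I)\cdot D_i^\sharp,\qquad\gamma_i=\kappa_i+sp_i. \]
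Replacing $N$ by $N+R$ changes \eqref{eq:lag} by
\begin{equation}\label{eq:var}
-\sum\gamma_iu_i+\tfrac12sR^2.
\end{equation}
On our fixed model the $\kappa_i$ can take only finitely many values. Let
$\kappa_*>0$ be a lower bound for the positive ones. We call $I$ \emph{short}
if $|s|p_j<\kappa_*$ on $I$ for every $j$ such that $p_j$ has a zero in $I$.

\emph{Step 2: no oscillation.} Suppose that $I$ is short, and that every index
is contracted, free or oscillating. We show that none is oscillating.

Let $j$ be oscillating, with $p_j$ zero at $\tau'<\tau''$ and positive between.
By the Hodge index theorem at time $\tau'$, we have $e=-(D_j^\sharp)^2>0$. The
function $x_j-p_j/e$ is a constant plus a non-negative combination of the other
$x_i$, so it is convex on $I$. It lies below $x_j$, and agrees with it at
$\tau'$ and $\tau''$. So if $u_j=-p_j/e$ on $[\tau',\tau'']$ and $u_j=0$
elsewhere, then $x_j+u_j$ is convex. The variation $R=u_jD_j^\sharp$ makes
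$p_j$ zero on $[\tau',\tau'']$ and does not decrease the other $p_i$. By
\eqref{eq:var} and minimality,
\[ \int_{\tau'}^{\tau''}\frac{p_j}{e}\Big(\kappa_j+\frac12sp_j\Big)d\tau
   \geqslant0. \]
Since $s<0$, this forces $\kappa_j>0$. As $I$ is short, $\gamma_j>0$ on $I$.

Next fix a compact subinterval of $I$. For all oscillating $j$ at once, let
$x_j+u_j$ be obtained by replacing $x_j$ with its chord over this subinterval,
so that $u_j\geqslant0$. The free $x_i$ lie below their chords. So for
oscillating $j$, the value of $p_j$ for $N+R$ is at least the chord of $p_j$,
which is non-negative. For small $\epsilon>0$ the variation $\epsilon R$ is
therefore allowed. It changes the integral by
$-\epsilon\sum\int\gamma_ju_j+O(\epsilon^2)$, so all $u_j$ vanish.

Thus every oscillating $x_j$ is affine on $I$, and then $p_j$ is concave. A
non-negative concave function with an interior zero vanishes identically, which
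is a contradiction.

\emph{Step 3: subdivision.} Let $k$ be the number of components of $\Delta$.
We cut $(-\infty,T)$ into at most $k+1$ intervals on which $\Delta_\tau$ is
constant, and cut further to make the intervals short. If $s$ is constant, it
is enough to cut where $|N_\tau|$ crosses the multiples of a small number,
because $N$ is monotone and $p_j$ is Lipschitz in $N$. By
Lemma~\ref{lem:basic}(i) this takes a bounded number of cuts. If $s=\tau$, we
first cut off a half-line on which $N_\tau$ is exceptional and
$|\tau||N_\tau|$ is small, and then do the same.

If an index is of none of the three types on one of these intervals, then the
zero set of $p_i$ is connected. At most two cuts make it contracted or free on
each part. These two properties, and shortness, pass to subintervals. After at
most $k$ rounds, each short interval is divided into at most $3^k$ intervals to
which Step 2 applies. On these, every index is contracted or free.

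\emph{Step 4: free indices.} Let $I$ be one of these intervals and let $i$ be
free. We claim that $\gamma_i=0$ between any two points $\tau'<\tau''$ of $I$
in the support of the measure $x_i''$.

By \eqref{eq:var}, applied to small multiples of $u$, we have
$\int\gamma_iu\leqslant0$ whenever $u$ is compactly supported in $I$ and
$x_i+u$ is convex. Take a compact interval $I'\subset I$ containing
$[\tau',\tau'']$ in its interior, and a function $F$ with $F''=-\gamma_i$.
Integrating by parts, we see that the restriction of $x_i''$ to $I'$ minimizes
the integral of $F$ among positive measures on $I'$ with the same mass and
barycentre. Subtract from $F$ an affine function supporting its convex envelope
on $I'$ at this barycentre. Then $F\geqslant0$ on $I'$, and $F=0$ on the
support of $x_i''$ in $[\tau',\tau'']$.

Consider a gap of this support in $[\tau',\tau'']$. At its two endpoints $F=0$
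and $F''\geqslant0$. On the gap $x_i$ is affine, so $p_i$ is concave, and
\[ F''=|s|\big(p_i-\kappa_i/|s|\big). \]
If $\kappa_i<0$ this is positive. If $\kappa_i\geqslant0$, then the bracket is
concave, because $1/|s|$ is convex in $\tau$, and so it is non-negative on the
whole gap. In both cases $F$ is convex on the gap, and hence zero. So $F=0$ on
$[\tau',\tau'']$, which proves the claim.

With at most $2k$ further cuts in $I$, we can therefore arrange that on each
interval every free index either has $x_i$ affine, or belongs to the set
$\mathcal{C}$ of free indices with $\gamma_i\equiv0$. For $i\in\mathcal{C}$ we
have $|s|p_i=\kappa_i>0$. On the unbounded interval the curves are exceptional
and $|s|p_i\to0$ at $-\infty$, so $\mathcal{C}$ is empty. There $N$ is affine,
and hence zero.

\emph{Step 5: conclusion.} Consider one of the bounded intervals. If $s$ is
constant, then $p_i$ is constant for $i\in\mathcal{C}$. The difference $R$
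between the chord of $N$ and $N$ is a combination of the $D_i^\sharp$ with
$i\in\mathcal{C}$, and it is orthogonal to each of them. So $R^2=0$, and
\eqref{eq:var} vanishes. Linear interpolation preserves convexity and nefness,
and (i) follows.

If $s=\tau$, let $Q=(D_i^\sharp\cdot D_j^\sharp)_{i,j\in\mathcal{C}}$, and let
$x$ and $\kappa$ be the corresponding vectors. The equations
$p_i=\kappa_i/|\tau|$ say that $Qx+\kappa/|\tau|$ is affine in $\tau$. Taking a
second difference in $\tau$, we get $\xi\geqslant0$ with $Q\xi<0$, so $Q$ is
negative definite. Thus $x$ is an affine function plus $w/|\tau|$, where
$w=-Q^{-1}\kappa$ is rational and non-negative. This proves (ii), with
$W=\sum w_iD_i^\sharp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (a) holds, then $\delta>0$, which gives (c). Suppose that (a) fails, so that
$\delta\leqslant0$. By Lemma~\ref{lem:exist} and
Proposition~\ref{prop:reg}(i), there is a nontrivial real test configuration on
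$(Y,\Delta)$ with
\[ \M(N)=\delta J(N)\leqslant0. \]
By Lemma~\ref{lem:basic}(ii), $s=\hat S+\delta$ is bounded uniformly for
$L\in\Omega$. So the number of pieces is at most some $r$ independent of $L$.
It remains to prove semialgebraicity.

The functional $\M-\delta J$ vanishes on $N$ and is non-negative on its
truncations. So there are times arbitrarily close to $T$ at which its integrand
is non-positive. At these times $\beta\leqslant0$, and hence
$h\leqslant|\hat S|P^2$. By Lemma~\ref{lem:degree} we have $P_T^2\geqslant c$
for a constant $c>0$ uniform on $\Omega$, and so all $P_j^2\geqslant c$.

The classes on $Y$ with $P^2\geqslant c$ and
$0<H\cdot P\leqslant\max_\Omega H\cdot L$ form a compact subset of the big
cone. On this set nefness is given by finitely many linear inequalities.
Consider the condition on $L\in\Omega$ that there is a nontrivial real test
configuration on $(Y,\Delta)$ with $r$ pieces, with all $P_j$ in this set, and
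with \eqref{eq:sum} non-positive. By the Tarski-Seidenberg theorem this
condition is semialgebraic. We have shown that for rational $L$ it holds
exactly when (a) fails.
\end{proof}

\begin{ex}\label{ex}
Suppose that $K$ is nef and not numerically trivial, and that $X$ contains
exactly one curve $D$ of negative self-intersection. Suppose also that $D$ is
smooth, of genus $g\geqslant1$. Put $e=-D^2$ and $u=|\hat S|\,L\cdot D$. We
claim that $c_1(L)$ contains a cscK metric if and only if
\begin{equation}\label{eq:ex}
2g-2<u+\sqrt{8eu/3}.
\end{equation}
By Kouvidakis~\cite{Kou}, this applies to the symmetric square of a very
general curve whose genus $g\geqslant4$ is a perfect square. There $D$ is the
diagonal and $e=4g-4$.

On the path $N=x(\tau)D$ we have $\beta=f'(x)$ where $x>0$, with
\[ f(x)=(L\cdot D)x+\tfrac12(u-2g+2)x^2+\tfrac16|\hat S|ex^3. \]
The inequality \eqref{eq:ex} says that $f>0$ on $(0,\infty)$.

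Suppose that \eqref{eq:ex} holds, and that a nontrivial real test configuration
has $\M(N)\leqslant0$. After truncating, we may assume that $\beta\leqslant0$ at
times arbitrarily close to $T$. Write $\pi_*N=xD+Z$, where $Z$ does not contain
$D$ and so is nef. Put $P'=\pi_*P$, and let $\Lambda$ be the nef class $K+D$ if
$x>0$, and $K$ if $x=0$. By Lemma~\ref{lem:basic}(iii),
\[ \beta\geqslant\Lambda\cdot P'-\tfrac12|\hat S|P'^2. \]
When the right side is non-positive, the class $|\hat S|P'-\Lambda$ has
non-negative square and positive degree on $P'$, so it is pseudoeffective. It is
then also pseudoeffective at all earlier times, and thus for all $\tau<T$.
Deleting $Z$ lowers the right side by
$(|\hat S|P'-\Lambda)\cdot Z+\frac12|\hat S|Z^2\geqslant0$. So
$\beta\geqslant f'(x)$ where $x>0$, and by \eqref{eq:beta} we have
$\beta\geqslant h$ where $x=0$.

If $x\equiv0$, this gives $\M(N)>0$. Otherwise let $q_1\leqslant\dots\leqslant
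q_n$ be the successive nonzero slopes of $x$, and let $c_j$ be the value of $x$
at the end of the $j$-th of these pieces. With $q_{n+1}=\infty$,
\[ \int_{x>0}f'(x)\,d\tau=\sum f(c_j)\big(q_j^{-1}-q_{j+1}^{-1}\big)>0. \]
In both cases we have a contradiction, so a cscK metric exists.

If \eqref{eq:ex} fails, let $c$ be the first positive zero of $f$, so that
$f'(c)\leqslant0$. The class $B=|\hat S|L-K$ has $B^2=K^2\geqslant0$ and
$B\cdot L=K\cdot L>0$. The class $B'=B-(1+|\hat S|c)D$ satisfies
$B'^2=(K+D)^2-2|\hat S|f'(c)\geqslant0$. It has the same positive degree as $B$
on the nef and big class $L+(L\cdot D)D/e$, so it is pseudoeffective. Then
$|\hat S|(L-cD)=B'+K+D$ is pseudoeffective and positive on $D$, and hence nef.
The path $N_\tau=\tau_+D$ with $T=c$ has $\M(N)=0$, so there is no cscK metric.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Since $(X,L)$ is K-unstable, $\delta<0$. Let $N$ be the minimizer of $\G$ from
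Lemma~\ref{lem:exist}. By Proposition~\ref{prop:reg}(ii) it is a path of the
stated form. Minimality under translation and rescaling shows that $\nu$ has
mean $\hat S$ and that $-\M(N)=\Vert N\Vert_2^2$. Since $\G(N)=-\rho^2/2$, we
get $\Vert N\Vert_2^2=\rho^2=\inf\Ca$.

We have $\hat S<T\leqslant0$. Truncation cannot decrease $\G$, so by
\eqref{eq:dG} there are times arbitrarily close to $T$ at which
$h\leqslant\frac12|\tau|P^2\leqslant|\hat S|P^2$. Lemma~\ref{lem:degree} then
gives $P_T^2\geqslant V/(1+m|\hat S|)^2$.

Finally let $\omega\in c_1(L)$. Approximate $N$ by test configurations as in
Proposition~\ref{prop:tc}. Let $\nu_j$ be their Duistermaat-Heckman measures,
and let $f_j$ be the functions given by Proposition~\ref{prop:ray}. Since
$S(\omega)-\hat S$ has integral zero, expanding the square gives
\[ \frac1V\int_X(S(\omega)-f_j)^2\,\omega^2\leqslant
   \Ca(\omega)+2M^\NA_j+\int(\tau-\hat S)^2\,d\nu_j. \]
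The upper limit of the right side is at most
$\Ca(\omega)+2\G(N)=\Ca(\omega)-\inf\Ca$. The left side bounds the squared
Wasserstein distance from $\nu_j$ to the distribution of $S(\omega)$, and
$\nu_j\to\nu$ in this distance. This proves the last claim.
\end{proof}

\end{document}
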